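\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\id}{\mathrm{id}}

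\begin{document}

\title[Kodaira dimension under embeddings]
{Kodaira dimension under embeddings of derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be smooth projective varieties of equal dimension in
characteristic zero, and suppose that the derived category of $X$ embeds
fully faithfully in that of $Y$. We prove that $K_X\leq K_Y$ on a
correspondence dominating both varieties, and that the canonical ring of
$X$ is a subring of the canonical ring of $Y$. In particular
$\kappa(X)\leq\kappa(Y)$. If $X$ is of general type, or if $-K_Y$ is big,
then $X$ is a birational contraction of $Y$. This extends theorems of
Orlov and Kawamata from equivalences to embeddings. The proof tests the
powers of the normalized Serre functor on the images of points.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{sec0}

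Write $D(X)$ for the bounded derived category of coherent sheaves on a
smooth projective variety $X$. An equivalence $D(X)\cong D(Y)$ commutes
with Serre functors, and for this reason it controls the canonical
classes. Orlov proved that it identifies the canonical rings and the
anticanonical rings \cite{Or2}. Kawamata proved that, if $K_X$ or $-K_X$
is big, then $X$ and $Y$ are birational and $K$-equivalent \cite{Ka1}.
Both results grew out of the reconstruction theorem of Bondal and Orlov
\cite{BO}.

A fully faithful functor $D(X)\to D(Y)$ does not commute with Serre
functors. Kawamata's DK-hypothesis \cite{Ka1,Ka2} predicts that such a
functor exists when $X$ and $Y$ are birational and $K_X\leq K_Y$, as
happens for blow-ups and standard flips. The problem treated here is the
converse: \emph{does an embedding between varieties of the same dimension
force an inequality of canonical classes, or at least of Kodaira
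dimensions?}

Two general constraints on embeddings are known. One is the inequality
$\dim X\leq\dim Y$, due to Olander \cite{Ol}. The other is that the
Hochschild homology of $X$ is a direct summand of that of $Y$ \cite{Ku}.
In equal dimension the latter controls $H^0(\omega_X)$, but not the higher
plurigenera. For instance, it does not prevent a surface of general type
with $p_g=q=0$ from being embedded in a rational surface. To our knowledge
the inequality $\kappa(X)\leq\kappa(Y)$ has not been proved before.

In the following four statements, $X$ and $Y$ are smooth projective
varieties \emph{of the same dimension} over an algebraically closed field
of characteristic zero, and $\Phi\colon D(X)\to D(Y)$ is a fully faithful
exact functor. The first one answers the question above.

\begin{theorem}[Theorem \ref{thm3.8}]
\label{thm0.1}
There is an irreducible closed subvariety $Z\subseteq X\times Y$, mapping
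onto both factors, with the following property. Let $\widetilde Z$ be a
resolution of $Z$, with projections $a\colon\widetilde Z\to X$ and
$b\colon\widetilde Z\to Y$. Then a positive multiple of $b^*K_Y-a^*K_X$
is linearly equivalent to an effective divisor.
\end{theorem}

The second concerns the canonical ring $R(X)$, the anticanonical ring
$R^-(X)$, and the corresponding dimensions $\kappa(X)$ and
$\kappa^{-1}(X)$.

\begin{theorem}[Theorem \ref{thm4.1}]
\label{thm0.2}
The following hold.
\begin{enumerate}
\item[(1)]
There is an injective homomorphism of graded algebras $R(X)\to R(Y)$,
which is bijective in degree one. In particular
$\kappa(X)\leq\kappa(Y)$.
\item[(2)]
There is an injective homomorphism of graded algebras
$R^-(Y)\to R^-(X)$. In particular $\kappa^{-1}(X)\geq\kappa^{-1}(Y)$.
\item[(3)]
If $Y$ is uniruled, then so is $X$.
\item[(4)]
If $\kappa(X)\geq0$, then $\cO_y$ lies in the essential image of $\Phi$
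for a general point $y\in Y$.
\end{enumerate}
\end{theorem}

Under a bigness assumption the correspondence is a birational map.

\begin{theorem}[Theorem \ref{thm5.1}]
\label{thm0.3}
Suppose that $K_X$ is big or that $-K_Y$ is big. Then there is a
birational contraction $Y\dashrightarrow X$ with respect to which
$K_X\leq K_Y$.
\end{theorem}

\begin{corollary}[Corollary \ref{cor5.2}]
\label{cor0.4}
The following hold.
\begin{enumerate}
\item[(1)]
If $Y$ is a rational surface, then $X$ is rational.
\item[(2)]
If $X$ is of general type and $K_Y$ is nef, then $\Phi$ is an
equivalence.
\item[(3)]
For a fixed Fano variety $Y$ there are finitely many possible $X$ up to
isomorphism. If $Y$ has Picard number one, then $X\cong Y$ and $\Phi$ is
an equivalence.
\end{enumerate}
\end{corollary}

Kodaira dimension is also studied in the Frobenius--Perron theory of Chen, Gao, Wicks,
J.~J.~Zhang, X.-H.~Zhang and Zhu \cite{CGWZZZ}. They normalize the Serre
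functor by a shift and test its powers on atomic objects. Testing on
skyscraper sheaves gives them the dimension of a variety, and the growth
of the same powers on the structure sheaf gives the Kodaira dimension
\cite[Propositions 3.3 and 3.6]{CGWZZZ}. An embedding need not preserve
the structure sheaf, but it does preserve atomic objects. We
test the normalized Serre functor of $Y$ on the objects $\Phi(\cO_x)$.

Adjunction gives a nonzero morphism
$\Phi(\cO_x)\to\Phi(\cO_x)\otimes\omega_Y$. The main point is that for
general $x$ it is \emph{not nilpotent} (Corollary \ref{cor3.6}). Indeed,
it pairs nontrivially with the top self-extension of $\cO_x$. This pairing
is a trace, so it is additive along filtrations, and it would vanish if
the morphism were nilpotent in a family.

Several ideas are borrowed. Taking determinants on the support of a
kernel, and then using bigness to bound the dimension of that support, is
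the method of \cite{Ka1}. The case $m=1$ of Lemma \ref{lem2.3}(1) is the
functoriality of Hochschild homology \cite{CW,Ku}. When
$H^0(\omega_X)\neq0$, Theorem \ref{thm0.2}(4) is closely related to the
theorem of Kawatani and Okawa on the base locus of $\omega_Y$ \cite{KO}.
The traces of Section \ref{sec3} are analogous to Mukai's differential
forms on moduli spaces of sheaves \cite{Mu}.

Section \ref{sec1} fixes notation and collects the cited facts. The
morphism comparing the two Serre functors is constructed in Section
\ref{sec2}. Theorem \ref{thm0.1} is proved in Section \ref{sec3}, Theorem
\ref{thm0.2} in Section \ref{sec4}, and Theorem \ref{thm0.3} and its
corollary in Section \ref{sec5}. Section \ref{sec6} contains examples and
questions. An additivity lemma is proved in the appendix.

\section{Preliminaries and notation}
\label{sec1}

The base field $\Bbbk$ is algebraically closed of characteristic zero.
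The letters $X$ and $Y$ denote smooth connected projective varieties of
positive dimension, and $p$ and $q$ are the projections of $X\times Y$ to
$X$ and $Y$. Functors are $\Bbbk$-linear. The points $x\in X$ and $y\in Y$
are closed. We write $\cH^i$ for cohomology sheaves.

\subsection{Atomic objects and Kodaira dimension}
\label{sec1.1}

Following \cite[Definition 1.3]{CGWZZZ}, an object $M$ is \emph{atomic} if
$\End(M)=\Bbbk$ and $\Hom(M,M[i])=0$ for $i<0$. The sheaves $\cO_x$ are
atomic. Moreover $\Hom(\cO_x,\cO_{x'}[i])=0$ for all $i$ if $x\neq x'$,
and $\Ext^{\dim X}(\cO_x,\cO_x)$ is one-dimensional. A fully faithful
exact functor preserves all these properties.

The \emph{normalized Serre functor} of $X$ is the Serre functor followed
by the shift $[-\dim X]$. It is the functor $-\otimes\omega_X$. Put
\[
R(X)=\bigoplus_{m\geq0}H^0(X,\omega_X^{m}),\qquad
R^-(X)=\bigoplus_{m\geq0}H^0(X,\omega_X^{-m}).
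\]
Then $\kappa(X)$ is the transcendence degree of $R(X)$ minus one, or
$-\infty$ if $R(X)=\Bbbk$. The anti-Kodaira dimension $\kappa^{-1}(X)$ is
defined in the same way from $R^-(X)$.

\subsection{Kernels}
\label{sec1.2}

A \emph{kernel} from $X$ to $Y$ is an object $\cE\in D(X\times Y)$. It
defines the functor $\Phi_\cE(A)=Rq_*(\cE\otimes^Lp^*A)$. We write $\circ$
for the convolution of kernels, and also for the convolution of a kernel
with a morphism of kernels. The composition of two morphisms is denoted by
a dot.

Let $\cW_X^m=\Delta_*\omega_X^m$, where $\Delta$ is the diagonal, and let
$\cW_X=\cW_X^1$. Thus $\cW_X^0$ is the identity kernel, and
\[
\cW_Y^n\circ\cE\circ\cW_X^m=\cE\otimes p^*\omega_X^m\otimes q^*\omega_Y^n.
\]

\begin{lemma}
\label{lem1.1}
Let $\cE$ be a kernel from $X$ to $Y$.
\begin{enumerate}
\item[(1)]
\cite{Or1,BV} Every fully faithful exact functor $D(X)\to D(Y)$ is
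isomorphic to one defined by a kernel.
\item[(2)]
\cite{CW} In the bicategory of kernels, $\cE$ has the left and right
adjoints
\[
\cE_L=\cE^\vee\otimes q^*\omega_Y[\dim Y],\qquad
\cE_R=\cE^\vee\otimes p^*\omega_X[\dim X].
\]
The units and counits induce adjunctions between the corresponding
functors.
\item[(3)]
$\Hom(\cW_X^0,\cW_X^m)=H^0(X,\omega_X^m)$, and $\cE\circ s$ is
multiplication by $p^*s$ for an element $s$ of this space. Likewise
$t\circ\cE$ is multiplication by $q^*t$ for $t\in H^0(Y,\omega_Y^m)$.
\item[(4)]
If $\Phi_\cE$ is fully faithful, then the counit
$c\colon\cE_L\circ\cE\to\cW_X^0$ is an isomorphism, and
$\cE\circ-\colon D(X\times X)\to D(X\times Y)$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (3) follows from the definitions. In (4), the cone of $c$ is a kernel
whose functor kills every $\cO_x$, so it is zero. By (2), the functor
$\cE\circ-$ has the left adjoint $\cE_L\circ-$ with counit $c\circ-$.
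Hence it is fully faithful.
\end{proof}

\subsection{Traces}
\label{sec1.3}

Let $d=\dim Y$. For $E\in D(Y)$ let
\[
\tr\colon\Hom(E,E\otimes\omega_Y[d])\longrightarrow H^d(Y,\omega_Y)=\Bbbk
\]
be the trace map. We use two standard facts.

\begin{lemma}
\label{lem1.2}
Retain this notation.
\begin{enumerate}
\item[(1)]
{\rm(Serre duality.)} The pairing
$(f,g)\mapsto\tr(f[d]\cdot g)$ between $\Hom(E,E\otimes\omega_Y)$ and
$\Hom(E,E[d])$ is perfect.
\item[(2)]
\cite[Ch.~V, \S3.7]{Il} Let $0\to E'\to E\to E''\to0$ be an exact sequence
of complexes of $\cO_Y$-modules, all three of which are perfect. Let
$\theta\colon E\to E\otimes\omega_Y[d]$ be a chain map sending $E'$ into
$E'\otimes\omega_Y[d]$, and let $\theta'$ and $\theta''$ be the maps
induced on $E'$ and $E''$. Then $\tr\theta=\tr\theta'+\tr\theta''$.
\end{enumerate}
\end{lemma}

\section{Comparison of the Serre functors}
\label{sec2}

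In Sections \ref{sec2}--\ref{sec5} we assume that $\dim X=\dim Y=d$ and
that $\Phi=\Phi_\cE$ is fully faithful. We put
\[
E_x=\Phi(\cO_x),\qquad \cL=p^*\omega_X^{-1}\otimes q^*\omega_Y.
\]

\subsection{The comparison morphism}
\label{sec2.1}

Because the dimensions agree, the kernels $\cW_X\circ\cE_L$ and
$\cE_R\circ\cW_Y$ are both isomorphic to
$\cE^\vee\otimes p^*\omega_X\otimes q^*\omega_Y[d]$. Fix an isomorphism
$j\colon\cW_X\circ\cE_L\to\cE_R\circ\cW_Y$. Let
$\varepsilon\colon\cE\circ\cE_R\to\cW_Y^0$ be the counit, and set
\[
\beta=(\varepsilon\circ\cW_Y)\cdot(\cE\circ j)\colon\quad
\cE\circ\cW_X\circ\cE_L\longrightarrow\cW_Y.
\]

\begin{definition}
\label{def2.1}
The \emph{comparison morphism} of $\Phi$ is
\[
\varphi=(\beta\circ\cE)\cdot(\cE\circ\cW_X\circ c^{-1})\colon\quad
\cE\circ\cW_X\longrightarrow\cW_Y\circ\cE.
\]
We also regard it as a morphism $\cE\to\cE\otimes\cL$, and we write
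$\varphi^m\colon\cE\to\cE\otimes\cL^m$ for its iterates.
\end{definition}

Under the adjunction between $\cE$ and $\cE_R$, the morphism $\varphi$
corresponds to
\begin{equation}
\label{E2.1.1}\tag{E2.1.1}
\gamma=(j\circ\cE)\cdot(\cW_X\circ c^{-1})\colon\quad
\cW_X\longrightarrow\cE_R\circ\cW_Y\circ\cE,
\end{equation}
which is an isomorphism. For each $x$ we fix a trivialization of
$\omega_X$ near $x$. Then $\varphi$ induces a morphism
$\varphi_x\colon E_x\to E_x\otimes\omega_Y$.

\begin{lemma}
\label{lem2.2}
We have $\varphi_x\neq0$ for every $x\in X$.
\end{lemma}

\begin{proof}
By \eqref{E2.1.1}, $\varphi_x$ is adjoint to an isomorphism
$\cO_x\to\Phi_{\cE_R}(E_x\otimes\omega_Y)$.
\end{proof}

\subsection{Transfer of pluricanonical forms}
\label{sec2.2}

Let $\mathcal B\subseteq D(Y)$ be the kernel of the left adjoint
$\Phi_{\cE_L}$. It is the left orthogonal of the image of $\Phi$. Since
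that image is admissible, it is in turn the right orthogonal of
$\mathcal B$.

\begin{lemma}
\label{lem2.3}
Let $m\geq1$.
\begin{enumerate}
\item[(1)]
For every $s\in H^0(X,\omega_X^m)$ there is $t\in H^0(Y,\omega_Y^m)$ such
that
\[
q^*t\cdot\id_\cE=p^*s\cdot\varphi^m,
\]
and such that $t$ vanishes on the support of every object of $\mathcal B$.
\item[(2)]
For every $t\in H^0(Y,\omega_Y)$ there is $s\in H^0(X,\omega_X)$ such that
$q^*t\cdot\id_\cE=p^*s\cdot\varphi$.
\item[(3)]
For every $t\in H^0(Y,\omega_Y^{-m})$ there is $s\in H^0(X,\omega_X^{-m})$
such that $p^*s\cdot\id_\cE=q^*t\cdot\varphi^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider
$g=p^*s\cdot\varphi^{m-1}\colon\cE\to\cW_Y^{m-1}\circ\cE\circ\cW_X$.
Let $u\colon\cW_Y^0\to\cE\circ\cE_L$ be the unit, and let $t$ be the
composite
\[
\cW_Y^0\xrightarrow{\;u\;}\cE\circ\cE_L
\xrightarrow{\;g\circ\cE_L\;}\cW_Y^{m-1}\circ\cE\circ\cW_X\circ\cE_L
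\xrightarrow{\;\cW_Y^{m-1}\circ\beta\;}\cW_Y^m.
\]
By Lemma \ref{lem1.1}(3) it is a section of $\omega_Y^m$. The triangle
identity gives $u\circ\cE=\cE\circ c^{-1}$. By the interchange law,
\[
(g\circ\cE_L\circ\cE)\cdot(\cE\circ c^{-1})
=(\cW_Y^{m-1}\circ\cE\circ\cW_X\circ c^{-1})\cdot g.
\]
Therefore $t\circ\cE=(\cW_Y^{m-1}\circ\varphi)\cdot g=p^*s\cdot\varphi^m$,
which is the required identity.

For $B\in\mathcal B$, the multiplication
$t\colon B\to B\otimes\omega_Y^m$ factors through
$\Phi\Phi_{\cE_L}(B)=0$. It is an isomorphism wherever $t$ is nonzero, so
$B$ vanishes there.

(2) By adjunction and \eqref{E2.1.1}, the map
$s\mapsto\varphi\cdot(\cE\circ s)$ is a bijection from
$\Hom(\cW_X^0,\cW_X)$ to $\Hom(\cE,\cW_Y\circ\cE)$. Take the preimage of
$t\circ\cE$.

(3) The morphism $q^*t\cdot\varphi^m$ goes from $\cE$ to
$\cE\circ\cW_X^{-m}$. By Lemma \ref{lem1.1}(3,4) it equals $\cE\circ s$
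for some $s$.
\end{proof}

The lemma is formal, and the sections it produces could be zero. Ruling
this out is the purpose of the next section.

\section{Traces on atomic objects}
\label{sec3}

\subsection{Twisted pairs}
\label{sec3.1}

A \emph{pair} $(\cF,\psi)$ consists of an object $\cF\in D(X\times Y)$ and
a morphism $\psi\colon\cF\to\cF\otimes\cL$. Its cohomology sheaves are
again pairs. If $\cF$ is a sheaf, a coherent subsheaf $\cF'$ is called
\emph{stable} when $\psi(\cF')\subseteq\cF'\otimes\cL$. In this case
$\cF'$ and $\cF/\cF'$ are pairs. We omit $\psi$ from the notation when it
is clear.

For each $x\in X$ fix a generator $\alpha_x$ of $\Ext^d(\cO_x,\cO_x)$.

\begin{definition}
\label{def3.1}
Let $(\cF,\psi)$ be a pair and put $F_x=\Phi_\cF(\cO_x)$.
\begin{enumerate}
\item[(1)]
The \emph{trace of the pair at $x$}, denoted by $\tr_x(\cF,\psi)$, is the
trace of the composite
\[
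F_x\xrightarrow{\;\Phi_\cF(\alpha_x)\;}F_x[d]
\xrightarrow{\;\psi_x[d]\;}F_x\otimes\omega_Y[d].
\]
\item[(2)]
The pair is \emph{negligible} if $\tr_x(\cF,\psi)=0$ for all $x$ in some
dense open subset of $X$.
\end{enumerate}
\end{definition}

The next lemma is proved in the appendix.

\begin{lemma}[Lemma \ref{lem7.1}]
\label{lem3.2}
Let $(\cF,\psi)$ be a pair and let $x\in X$.
\begin{enumerate}
\item[(1)]
If $\cF$ is a sheaf and $\cF'$ is a stable subsheaf, then
$\tr_x(\cF)=\tr_x(\cF')+\tr_x(\cF/\cF')$.
\item[(2)]
In general, $\tr_x(\cF)=\sum_i\pm\tr_x(\cH^i(\cF))$.
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{lem3.3}
Let $(\cF,\psi)$ be a pair in which $\cF$ is a sheaf. Then $\cF$ has a
finite filtration by stable subsheaves such that
\begin{enumerate}
\item[(a)]
every factor is a nonzero torsion-free sheaf on an integral closed
subvariety of $X\times Y$, and
\item[(b)]
on every factor, the map induced by $\psi$ is zero or injective.
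\end{enumerate}
\end{lemma}

\begin{proof}
By the ascending chain condition it suffices to find one stable subsheaf
satisfying (a) and (b) when $\cF\neq0$. Let $Z$ be minimal among the
closures of the associated points of $\cF$. Let $\cF'$ be the subsheaf
annihilated by the ideal of $Z$. It is stable and nonzero. Its only
associated point is the generic point of $Z$, so it is torsion-free on
$Z$. If $\psi$ is injective on $\cF'$, take $\cF'$. Otherwise take the
kernel of $\psi|_{\cF'}$.
\end{proof}

\begin{lemma}
\label{lem3.4}
Let $(\cF,\psi)$ be a pair in which $\cF$ is a sheaf. It is negligible in
each of the following cases.
\begin{enumerate}
\item[(1)]
$\psi=0$.
\item[(2)]
$p(\Supp\cF)\neq X$.
\item[(3)]
$q(\Supp\cF)\neq Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (1) is clear. In case (2) we have $F_x=0$ for general $x$.

In case (3), let $V\subsetneq Y$ be a reduced closed subscheme with
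$\Supp\cF\subseteq X\times V$. We use induction on $\dim V$; there is
nothing to prove when $V$ is empty. The subsheaves obtained from $\cF$ by
multiplying by powers of the ideal of $X\times V$ are stable. By Lemma
\ref{lem3.2}(1) we may therefore assume that $\cF$ is a sheaf on
$X\times V$.

Let $\widetilde V$ be the disjoint union of projective resolutions of the
irreducible components of $V$, and let $\pi\colon\widetilde V\to Y$ be the
natural map. It induces an isomorphism over $V\setminus V'$ for some
closed subset $V'$ with $\dim V'<\dim V$. Put
\[
\rho=\id\times\pi\colon X\times\widetilde V\to X\times Y,
\]
and let $\cG$ be the ordinary, underived pullback $\rho^*\cF$. Pulling
back $\psi$ and using the projection formula makes $R\rho_*\cG$ a pair.
The natural map $\cF\to\rho_*\cG$ is compatible with these structures.

The sheaf $\cG$ is flat over a dense open subset of $X$. For $x$ in that
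subset, $G_x=\Phi_\cG(\cO_x)$ is a coherent sheaf on $\widetilde V$. The
components of $\widetilde V$ are smooth and projective of dimension less
than $d$, so $\Ext^d(G_x,G_x)=0$. Hence $\Phi_\cG(\alpha_x)=0$. Since
$\Phi_{R\rho_*\cG}=R\pi_*\Phi_\cG$, the pair $R\rho_*\cG$ is negligible.

The sheaves $R^i\rho_*\cG$ for $i>0$ are supported on $X\times V'$, and so
are the kernel and the cokernel of $\cF\to\rho_*\cG$. All of these are
negligible by induction. Lemma \ref{lem3.2}(2) now shows that $\rho_*\cG$
is negligible, and Lemma \ref{lem3.2}(1) shows that $\cF$ is negligible.
\end{proof}

\subsection{Essential factors}
\label{sec3.2}

We apply these lemmas to the pair $(\cE,\varphi)$. For each $i$ fix a
filtration of $\cH^i(\cE)$ as in Lemma \ref{lem3.3}. There are finitely
many factors in total. A factor is called \emph{essential} if $\varphi$
induces an injective map on it.

\begin{proposition}
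\label{pro3.5}
There is an essential factor whose support maps onto both $X$ and $Y$.
\end{proposition}

\begin{proof}
Since $\Phi$ is fully faithful, $\Phi(\alpha_x)$ spans $\Hom(E_x,E_x[d])$.
By Lemma \ref{lem2.2}, $\varphi_x$ is a nonzero element of the dual space.
So Lemma \ref{lem1.2}(1) gives
\[
\tr_x(\cE,\varphi)\neq0\qquad\text{for every }x\in X.
\]
By Lemma \ref{lem3.2}, some factor is not negligible. By Lemma
\ref{lem3.4}, this factor is essential and its support maps onto $X$ and
onto $Y$.
\end{proof}

In the language of \cite{CGWZZZ}, the next corollary says that the atomic
object $E_x$ detects every positive power of the normalized Serre functor
of $Y$.

\begin{corollary}
\label{cor3.6}
For all $x$ in a dense open subset of $X$ and all $m\geq1$, the iterate
$\varphi_x^m\in\Hom(E_x,E_x\otimes\omega_Y^m)$ is nonzero.
\end{corollary}

\begin{proof}
Let $\cF$ be a factor of $\cH^i(\cE)$ as in Proposition \ref{pro3.5}, and
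let $Z$ be its support. The map induced on $\cF$ is bijective over a dense
open subset $Z^\circ$ of $Z$. Choose a dense open subset
$U\subseteq p(Z^\circ)$ over which all the factors are flat. For $x\in U$,
the restriction of $\cF$ to $\{x\}\times Y$ is a subquotient of
$\cH^i(E_x)$. At a point of $Z^\circ$ over $x$, it has a nonzero stalk on
which $\varphi_x$ acts bijectively.
\end{proof}

\subsection{Proof of Theorem \ref{thm0.1}}
\label{sec3.3}

\begin{lemma}
\label{lem3.7}
Let $Z$ be the support of an essential factor of rank $r$. Let
$\nu\colon\widetilde Z\to Z$ be a resolution, and put $a=p\nu$ and
$b=q\nu$. Then $r(b^*K_Y-a^*K_X)$ is linearly equivalent to an effective
divisor.
\end{lemma}

\begin{proof}
Let $\cG$ be the pullback of the factor to $\widetilde Z$, modulo torsion.
Then $\varphi$ induces a map $\cG\to\cG\otimes\nu^*\cL$ that is
generically bijective. The reflexive hull $\det\cG$ of $\bigwedge^r\cG$ is
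a line bundle. We obtain a nonzero map
$\det\cG\to\det\cG\otimes\nu^*\cL^r$, that is, a nonzero section of
$\nu^*\cL^r$.
\end{proof}

\begin{theorem}
\label{thm3.8}
There is an irreducible closed subvariety $Z\subseteq\Supp\cE$, mapping
onto $X$ and onto $Y$, such that on every resolution of $Z$ a positive
multiple of $b^*K_Y-a^*K_X$ is linearly equivalent to an effective
divisor.
\end{theorem}

\begin{proof}
Combine Proposition \ref{pro3.5} and Lemma \ref{lem3.7}.
\end{proof}

\section{Canonical rings and Kodaira dimension}
\label{sec4}

We now return to the transfer of forms in Lemma \ref{lem2.3}.

\begin{theorem}
\label{thm4.1}
The following hold.
\begin{enumerate}
\item[(1)]
There is an injective homomorphism of graded algebras
$\iota\colon R(X)\to R(Y)$, bijective in degree one, such that
$q^*\iota(s)\cdot\id_\cE=p^*s\cdot\varphi^m$ for $s$ of degree $m$.
Consequently $\kappa(X)\leq\kappa(Y)$.
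\item[(2)]
There is an injective homomorphism of graded algebras
$\iota^-\colon R^-(Y)\to R^-(X)$ such that
$p^*\iota^-(t)\cdot\id_\cE=q^*t\cdot\varphi^m$ for $t$ of degree $m$.
Consequently $\kappa^{-1}(X)\geq\kappa^{-1}(Y)$.
\item[(3)]
If $Y$ is uniruled, then so is $X$.
\item[(4)]
Every object of $\mathcal B$ is supported on the common zero locus of the
sections $\iota(s)$, where $s$ is homogeneous of positive degree. For $y$
outside this locus, $\cO_y$ lies in the essential image of $\Phi$. The
locus is a proper subset of $Y$ if $\kappa(X)\geq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(\cF,\psi)$ be an essential factor as in Proposition \ref{pro3.5}.
The sheaf $\cF$ is torsion-free on an integral variety dominating $X$ and
$Y$. Hence every nonzero section of a line bundle on $X$ or on $Y$ acts
injectively on $\cF$. So does $\psi$.

(1) Let $s\in H^0(X,\omega_X^m)$ with $m\geq1$. Lemma \ref{lem2.3}(1)
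provides a section $t$ satisfying
\begin{equation}
\label{E4.1.1}\tag{E4.1.1}
q^*t\cdot\id_\cF=p^*s\cdot\psi^m.
\end{equation}
This equation determines $t$, and we put $\iota(s)=t$. In degree zero let
$\iota$ be the identity. Uniqueness in \eqref{E4.1.1} shows that $\iota$
is linear and multiplicative. If $s\neq0$, the right-hand side of
\eqref{E4.1.1} is injective, so $t\neq0$. Surjectivity in degree one is
Lemma \ref{lem2.3}(2).

(2) Argue in the same way, using Lemma \ref{lem2.3}(3) and the equation
$p^*s\cdot\id_\cF=q^*t\cdot\psi^m$.

(3) By \cite{BDPP}, a smooth projective variety is not uniruled if and
only if its canonical class is pseudoeffective. Suppose that $K_X$ is
pseudoeffective. By Theorem \ref{thm3.8}, so is $b^*K_Y$. Since $b$ is
surjective, $K_Y$ is pseudoeffective.

(4) The first statement is part of Lemma \ref{lem2.3}(1). If $y$ is
outside the locus, then $\Hom(B,\cO_y)=0$ for all $B\in\mathcal B$, so
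$\cO_y$ is in the image of $\Phi$. The last statement follows from the
injectivity of $\iota$.
\end{proof}

\section{Birational consequences}
\label{sec5}

Let $X$ and $Y$ be birational, and let $a\colon\widetilde Z\to X$ and
$b\colon\widetilde Z\to Y$ be a common resolution. Write
\[
K_{\widetilde Z}=a^*K_X+A=b^*K_Y+B,
\]
where $A$ and $B$ are the relative canonical divisors. They are effective,
and their supports are the exceptional divisors of $a$ and of $b$. As in
\cite{Ka2}, we write $K_X\leq K_Y$ if $A\geq B$. In that case every
$b$-exceptional divisor is $a$-exceptional. This means that
$Y\dashrightarrow X$ is a \emph{birational contraction}: its inverse
contracts no divisor.

\subsection{Proof of Theorem \ref{thm0.3}}
\label{sec5.1}

\begin{theorem}
\label{thm5.1}
Suppose that $K_X$ is big or that $-K_Y$ is big. Over a dense open subset
of $X$, the support of $\cE$ is the graph of a birational map
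$X\dashrightarrow Y$. With respect to this map, $K_X\leq K_Y$.
\end{theorem}

\begin{proof}
Let $N$ be the union of the supports of the essential factors. By
Proposition \ref{pro3.5}, some irreducible component $Z$ of $N$ maps onto
both $X$ and $Y$. It is itself the support of an essential factor. Let
$\nu,a,b,r$ be as in Lemma \ref{lem3.7}, and write
$r(b^*K_Y-a^*K_X)\sim D$ with $D$ effective.

\medskip
\noindent
Step 1: $\dim Z=d$. Suppose first that $K_X$ is big. Write
$mK_X\sim H+M$ with $m>0$, $H$ ample and $M$ effective. Then
\[
mr\,b^*K_Y\sim mD+r\,a^*H+r\,a^*M.
\]
Assume that $\dim Z>d$. Then through a general point of $\widetilde Z$
there is an irreducible curve $C$ contracted by $b$. It is not contained
in the support of $D+a^*M$. It is not contracted by $\nu$, and hence not
by $a$. So the left-hand side has degree zero on $C$, while the right-hand
side has positive degree. This is a contradiction.

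If instead $-K_Y$ is big, write $-mK_Y\sim H+M$ and use
\[
-mr\,a^*K_X\sim mD+r\,b^*H+r\,b^*M
\]
on a curve contracted by $a$.

\medskip
\noindent
Step 2: Splitting off the part supported on $Z$. Let $K$ be the function
field of $X$. Let $Y_K$ be the generic fiber of $p$, and let $E$ be the
restriction of $\cE$ to $Y_K$. By Step 1, the generic point $z$ of $Z$ is
a closed point of $Y_K$. Let $(S,\mathfrak m)$ be the local ring at $z$.
After trivializing $\cL$ at $z$, the morphism $\varphi$ becomes an
endomorphism $f$ of the perfect complex $E_z$ over $S$.

The endomorphism $f$ is not nilpotent, because it acts injectively on a
nonzero subquotient of the cohomology. Let $\mathfrak p\neq\mathfrak m$ be
a prime of $S$. Since $Z$ is an irreducible component of $N$, the point
$\mathfrak p$ does not lie in $N$. So $f$ induces zero on every factor at
$\mathfrak p$, and therefore acts nilpotently on the cohomology of the
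localization $(E_z)_{\mathfrak p}$. An endomorphism of a bounded complex
that is nilpotent on cohomology is nilpotent. Hence $f$ is nilpotent at
$\mathfrak p$.

Consider the commutative algebra $T=S[f]\subseteq\End(E_z)$, which is
finite over $S$. The supports of the $S$-modules $f^nT$ form a decreasing
sequence of closed sets, and every $\mathfrak p\neq\mathfrak m$ is
eventually omitted. Hence $f^nT$ has finite length for large $n$. It
follows that $f^nT=f^{2n}T$ for large $n$, and so $f^nT=eT$ for an
idempotent $e$. This idempotent is nonzero, and it is annihilated by a
power of $\mathfrak m$.

Thus $e$ defines a nonzero direct summand $F$ of $E_z$ with cohomology of
finite length. Regard $F$ as an object of $D(Y_K)$ supported at $z$. The
morphisms between $F$ and $E$, in either direction, can be computed on the
stalks at $z$. Therefore $F$ is a direct summand of $E$.

\medskip
\noindent
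Step 3: Birationality. We have $\End(E_x)=\Bbbk$ for all $x$. Generic base
change for $Rp_*R\mathcal{H}om(\cE,\cE)$ gives $\End(E)=K$. Hence $E\cong
F$. The action of $S$ on $F$ is a $K$-algebra homomorphism
$S\to\End(E)=K$ that kills a power of $\mathfrak m$. So the residue field
of $z$ is $K$.

Consequently, over a dense open subset $U\subseteq X$, the support of
$\cE$ is the graph of a dominant morphism $h\colon U\to Y$. For $x\in U$
the object $E_x$ is nonzero and is supported at $h(x)$. Two nonzero
objects supported at the same closed point admit a nonzero morphism after
a shift: map the top cohomology of the first onto the residue field, and
embed that in the bottom cohomology of the second. Since the objects $E_x$
are pairwise orthogonal, $h$ is injective. In characteristic zero it is
therefore birational.

\medskip
\noindent
Step 4: The inequality. Now $a$ and $b$ are birational, and
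$b^*K_Y-a^*K_X\sim A-B$. Hence $rA\sim rB+D$. As $A$ is effective and
$a$-exceptional, $rA$ is the only member of its linear system. Thus
$rA=rB+D$, and $A\geq B$.
\end{proof}

\subsection{Proof of Corollary \ref{cor0.4}}
\label{sec5.2}

\begin{corollary}
\label{cor5.2}
The following hold.
\begin{enumerate}
\item[(1)]
If $Y$ is a rational surface, then $X$ is rational.
\item[(2)]
If $X$ is of general type and $K_Y$ is nef, then $\Phi$ is an
equivalence.
\item[(3)]
If $Y$ is Fano, then $X$ belongs to a finite set of isomorphism classes
depending only on $Y$. If moreover $Y$ has Picard number one, then
$X\cong Y$ and $\Phi$ is an equivalence.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Theorem \ref{thm4.1}(1) gives $H^0(X,\omega_X^2)=0$. The Hochschild
homology of $Y$ is concentrated in degree zero, and that of $X$ is a
direct summand of it \cite{Ku}. By the Hochschild--Kostant--Rosenberg
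theorem, $H^1(X,\cO_X)=0$. Now apply Castelnuovo's criterion.

(2) By Theorem \ref{thm5.1}, $X$ and $Y$ are birational. So they have the
same plurigenera, and $\iota$ is bijective. The divisor $K_Y$ is nef and
big, hence semiample by the base point free theorem. The locus in Theorem
\ref{thm4.1}(4) is therefore empty, and $\mathcal B=0$.

(3) A Fano variety is a Mori dream space \cite[Corollary 1.3.2]{BCHM}. A
Mori dream space has only finitely many birational contractions onto
$\mathbb Q$-factorial projective varieties \cite[Proposition 1.11]{HK}.
So the first assertion follows from Theorem \ref{thm5.1}.

Suppose that $\Pic Y$ has rank one. The group $\Pic X$ is the quotient of
$\Pic Y$ by the classes of the divisors contracted by
$Y\dashrightarrow X$. Since $\Pic X$ is infinite, no divisor is
contracted. Thus $X$ and $Y$ are isomorphic in codimension one, and both
have Picard number one. The strict transform of an ample effective divisor
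is then ample and has the same section ring. Hence $X\cong Y$.

It follows that $\iota^-$ is bijective. Choose $m\geq1$ such that
$\omega_X^{-m}$ is globally generated. Given $x\in X$, there is a section
$t$ of $\omega_Y^{-m}$ such that $\iota^-(t)$ does not vanish at $x$. By
Theorem \ref{thm4.1}(2), the product $q^*t\cdot\varphi^m$ is an
isomorphism near $\{x\}\times Y$. Its factors commute, so $\varphi$ is an
isomorphism there. Thus $E_x\cong E_x\otimes\omega_Y$ for all $x$. By
Bridgeland's criterion \cite[Theorem 5.4]{Br}, a fully faithful
$\Phi_\cE$ with this property is an equivalence.
\end{proof}

\section{Examples and questions}
\label{sec6}

\begin{example}
\label{ex6.1}
Let $\pi\colon Y\to X$ be the blow-up of a smooth connected subvariety of
codimension $e\geq2$, with exceptional divisor $M$, and let $\Phi=L\pi^*$.
The kernel is the structure sheaf of the graph of $\pi$. Up to a scalar,
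$\varphi$ is the canonical section of $\cO_Y((e-1)M)$. Thus $\varphi$ need
not be an isomorphism. For the blow-up of a point in $\mathbb P^2$, the
map $\iota^-$ is not surjective.
\end{example}

\begin{example}
\label{ex6.2}
The hypotheses of the main theorems cannot be omitted.
\begin{enumerate}
\item[(1)]
The category $D(X)$ embeds in $D(X\times\mathbb P^1)$, and
$\kappa(X\times\mathbb P^1)=-\infty$. So Theorem \ref{thm0.2} already
fails when $\dim Y=\dim X+1$.
\item[(2)]
An abelian variety is derived equivalent to its dual through the
Poincar\'e bundle. In general the two are not birational, so Theorem
\ref{thm0.3} needs a bigness assumption. Here $Z=X\times Y$.
\end{enumerate}
\end{example}

\begin{remark}
\label{rem6.3}
By Corollary \ref{cor5.2}(1), the derived category of a surface with
$p_g=q=0$ and $\kappa\geq0$ does not embed in that of any rational
surface. This applies to Dolgachev surfaces, Barlow surfaces and fake
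projective planes. Their Hochschild homology, like that of a rational
surface, is concentrated in degree zero.
\end{remark}

The map $\iota$ is bijective in degree one. By Theorem \ref{thm5.1} it is
bijective in all degrees when $X$ is of general type. We have not proved
more than this.

\begin{question}
\label{que6.4}
Let $D(X)$ embed in $D(Y)$, where $\dim X=\dim Y$.
\begin{enumerate}
\item[(1)]
Is $\iota$ always an isomorphism? Is it at least true that
$\kappa(X)=\kappa(Y)$ whenever $\kappa(X)\geq0$?
\item[(2)]
Does Theorem \ref{thm0.1} hold in positive characteristic? Our proof of
Lemma \ref{lem3.4}(3) uses resolution of singularities.
\end{enumerate}
\end{question}

\section{Appendix: Proof of Lemma \ref{lem3.2}}
\label{sec7}

Traces need not be additive for an arbitrary morphism of distinguished
triangles. We therefore work with complexes, so that Lemma
\ref{lem1.2}(2) applies.

\begin{lemma}
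\label{lem7.1}
Let $(\cF,\psi)$ be a pair and let $x\in X$.
\begin{enumerate}
\item[(1)]
If $\cF$ is a sheaf and $\cF'$ is a stable subsheaf, then
$\tr_x(\cF)=\tr_x(\cF')+\tr_x(\cF/\cF')$.
\item[(2)]
In general, $\tr_x(\cF)=\sum_i\pm\tr_x(\cH^i(\cF))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an affine neighborhood $U$ of $x$ on which the fixed trivialization
of $\omega_X$ is defined, and on which the ideal of $x$ is generated by a
regular sequence. Let $P$ be the Koszul resolution of $\cO_x$ on $U$.
Represent $\alpha_x$ by a chain map $\alpha\colon P\to P[d]$.

For a bounded complex $I$ of quasi-coherent sheaves on $U\times Y$ with
coherent cohomology, put
\[
M(I)=q_*(I\otimes p^*P).
\]
The projection $U\times Y\to Y$ is affine, and $P$ is a bounded complex of
free modules. Hence $M$ takes short exact sequences of complexes to short
exact sequences, and it preserves quasi-isomorphisms. If $I$ represents
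the restriction of a kernel $\cF$, then $M(I)$ represents the perfect
complex $F_x$. A chain map $\psi\colon I\to I\otimes q^*\omega_Y$ gives a
chain map
\[
\theta_I=q_*(\psi\otimes p^*\alpha)\colon
M(I)\longrightarrow M(I)\otimes\omega_Y[d].
\]
It represents the composite in Definition \ref{def3.1}(1), and it is
natural in $(I,\psi)$. By Lemma \ref{lem1.2}(2), for every subcomplex $I'$
with coherent cohomology that is preserved by $\psi$, we have
\begin{equation}
\label{E7.1.1}\tag{E7.1.1}
\tr\theta_I=\tr\theta_{I'}+\tr\theta_{I/I'}.
\end{equation}

(1) Apply \eqref{E7.1.1} with $I=\cF$ and $I'=\cF'$.

(2) Represent the restriction of $\cF$ by a bounded below complex $J$ of
injective quasi-coherent sheaves. The complex $J\otimes q^*\omega_Y$ also
consists of injectives, so $\psi$ is represented by a chain map. This map
preserves the canonical truncations $\tau_{\leq i}J$, and
$\tau_{\leq n}J$ is a bounded complex representing $\cF$ when $n$ is
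large. The natural map
\[
\tau_{\leq i}J/\tau_{\leq i-1}J\longrightarrow\cH^i(\cF)[-i]
\]
is a quasi-isomorphism compatible with $\psi$. Shifting a pair changes its
trace at most by a sign. The formula follows by applying \eqref{E7.1.1}
repeatedly.
\end{proof}

\end{document}
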